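\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\Inj}{\operatorname{InjRad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cov}{\operatorname{Cov}}

\title[Eigenstate thermalization on large hyperbolic surfaces]{Eigenstate Thermalization to All Orders and the Semicircle Law on Large Hyperbolic Surfaces}
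\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the matrix of a multiplication observable in a Laplace eigenbasis of a compact hyperbolic surface of large genus. Under the hypotheses of the large-scale quantum ergodicity and quantum mixing theorems, we find the asymptotics of the spectral averages of cyclic products of any number of matrix elements, for every pattern of coincidences among the indices. The answer is the one predicted by the full eigenstate thermalization hypothesis of Foini, Kurchan, and Pappalardi. Quantum ergodicity and quantum mixing are its two cases of order two. We also prove that, in a short spectral window, the matrix of a mean-zero observable obeys Wigner's semicircle law. No randomness is required. The theorems hold for every eigenbasis, and they apply to arithmetic and to Weil--Petersson random surfaces of genus $g$, in windows of any width $\delta$ with $1/\log g\ll\delta\ll1$. The key step is the absolute convergence of an integral of free cumulants over polygons in the hyperbolic plane.
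\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $X$ be a compact connected hyperbolic surface of area $|X|$. Let $\{\psi_j\}$ be an orthonormal basis of Laplace eigenfunctions, with eigenvalues $\lambda_j=\frac14+\rho_j^2$, where $\rho_j\in[0,\infty)\cup i(0,\frac12]$. An observable is, for us, a bounded real measurable function $a$ on $X$ acting by multiplication. It has a matrix
\[
A_{jl}=\langle\psi_j,a\psi_l\rangle .
\]
A basic prediction of quantum chaos is that this matrix resembles a random matrix, although nothing in its definition is random.

Two weak consequences of the prediction are classical. The quantum ergodicity theorem \cite{Shn74,CdV85,Zel87} says that most diagonal entries are close to the mean of $a$. Zelditch's quantum mixing theorem \cite{Zel90,Zel96} says that the off-diagonal entries do not concentrate at any one energy difference. Both concern a fixed manifold at large energy. In the large-scale setting, introduced for graphs by Anantharaman and Le Masson \cite{AL15}, the energy stays bounded and the space grows. Put
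\[
\vartheta_X(R)=|\{x\in X:\Inj_X(x)<R\}|/|X| .
\]
The standard hypotheses on a sequence $(X_n)$ are the following.
\begin{itemize}
\item[\textbf{(BSC)}] Benjamini--Schramm convergence: $\vartheta_{X_n}(R)\to0$ for every $R>0$.
\item[\textbf{(EXP)}] Expander property: $\inf_n\lambda_1(X_n)>0$.
\item[\textbf{(UND)}] Uniform discreteness: $\inf_n\Inj_{X_n}>0$.
\end{itemize}
We usually omit the index $n$ from eigenfunctions, eigenvalues, and observables.

\begin{theorem}[Le Masson--Sahlsten \cite{LS17}, Hippi \cite{Hip25}]\label{thm:known}
Assume \textbf{(BSC)}, \textbf{(EXP)}, and \textbf{(UND)}. Let $a$ be uniformly bounded with mean zero, and let $I\subset(0,\infty)$ be a compact interval. Then, uniformly in $\omega\in\RR$,
\[
\lim_{n\to\infty}\frac1{|X_n|}\sum_{\rho_j\in I}|A_{jj}|^2=0,\qquad
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{|X_n|}\sum_{\substack{\rho_j,\rho_l\in I,\ j\ne l\\|\rho_j-\rho_l-\omega|<\delta}}|A_{jl}|^2=0 .
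\]
\end{theorem}

One or both of these statements have been extended to other locally symmetric spaces \cite{ABL22,BMMP26}, to more general observables \cite{AS26}, to Schr\"odinger operators \cite{HLMSU26}, and to Schreier graphs \cite{BLS26}. All of these results are quadratic in the matrix elements. They say nothing about the correlations between entries, and it is these correlations that separate a random matrix from a highly structured one.

The papers \cite{Hip25,HLMSU26} point to the eigenstate thermalization hypothesis (ETH) of Deutsch and Srednicki \cite{Deu91,Sre99} as the larger picture. In its full form, due to Foini and Kurchan \cite{FK19} and to Pappalardi, Foini, and Kurchan \cite{PFK22}, the hypothesis describes all the cyclic correlations. Let $\mathcal N$ denote the scale of the density of states, which for us is $|X|$. The predictions are as follows.
\begin{itemize}
\item[(I)] For distinct indices, the local average of $A_{j_1j_2}A_{j_2j_3}\cdots A_{j_kj_1}$ is $\mathcal N^{1-k}$ times a smooth function of the $k$ energies.
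\item[(II)] If indices are repeated in a non-crossing pattern, the average factorizes over the loops that are formed.
\item[(III)] Crossing patterns are negligible.
\end{itemize}
A related prediction concerns the block of $A$ cut out by a narrow energy window \cite{RDSG20,PFK24}.
\begin{itemize}
\item[(IV)] This block has the eigenvalue distribution of a Wigner matrix.
\end{itemize}
The mathematical theory of ETH has mostly concerned Hamiltonians that are themselves random matrices; see Cipolloni, Erd\H{o}s, and Schr\"oder \cite{CES21,CES22}. The asymptotic freeness that comes with (I)--(III) has also been derived for dual-unitary circuits \cite{CKF25}. To our knowledge, (I)--(IV) have not been established for the Laplacian on any deterministic family of manifolds or graphs. We prove all four, under exactly the hypotheses of Theorem \ref{thm:known}.

\subsection{Main theorems}

We first define the functions of energy that appear in (I). Write $X=\Gamma\backslash\HH$ and $G=PSL_2(\RR)$, and fix a point $o\in\HH$. Let $a_1,\dots,a_k$ be observables and let $x_1,\dots,x_k\in\HH$. For $B\subset[k]=\{1,\dots,k\}$ put
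\[
m(x_B)=\int_{\Gamma\backslash G}\prod_{i\in B}a_i(hx_i)\,dh,
\]
where $dh$ is the invariant probability measure. Thus $m$ is the average of the observables over all placements of the configuration on $X$. Its \emph{free cumulants} $c(x_B)$ are defined recursively by
\begin{equation}\label{eq:cum}
m(x_B)=\sum_{\sigma\in\NC(B)}\ \prod_{B'\in\sigma}c(x_{B'}),
\end{equation}
where $\NC(B)$ is the set of non-crossing partitions of the ordered set $B$. Let $\phi_s$ be the spherical function with eigenvalue $\frac14+s^2$. With $x_1=o$ and $x_0=x_k$, define
\begin{equation}\label{eq:kappa}
\kappa(a_1,\dots,a_k;s_1,\dots,s_k)=\int_{\HH^{k-1}}c(x_1,\dots,x_k)\prod_{i=1}^k\phi_{s_i}\big(d(x_{i-1},x_i)\big)\,dx_2\cdots dx_k .
\end{equation}
The convergence of this integral is part of Theorem \ref{thm:quant} below. For $k=1$ it is the mean of $a_1$.

Let $d\nu(s)=\frac1{2\pi}s\tanh(\pi s)\,ds$ be the Plancherel measure on $[0,\infty)$. Call a function on $[0,\infty)$ \emph{admissible} if it is bounded, compactly supported, and Riemann integrable. Admissible functions are set equal to zero at imaginary arguments. For admissible $f_1,\dots,f_k$ and a partition $\pi$ of $[k]$, put
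\[
S_\pi=\frac1{|X|}\sum_{j\sim\pi}\ \prod_{i=1}^kf_i(\rho_{j_i})\,\langle\psi_{j_i},a_i\psi_{j_{i+1}}\rangle,\qquad j_{k+1}=j_1 .
\]
Here $j\sim\pi$ means that $j_i=j_{i'}$ if and only if $i$ and $i'$ lie in the same block of $\pi$.

Consider the cycle with vertices $1,\dots,k$ in which edge $i$ goes from vertex $i$ to vertex $i+1$. If $\pi$ is non-crossing, then gluing the vertices in each block produces a \emph{cactus}: every edge lies on exactly one simple loop. Let $\pi^c$ be the partition of the edges into these loops. Attach a variable $s_V$ to each block $V\in\pi$, write $s_i=s_V$ for $i\in V$, and put
\[
\cK_\pi(f_1,\dots,f_k)=\int\prod_{B\in\pi^c}\kappa(a_B;s_B)\prod_{i=1}^kf_i(s_i)\prod_{V\in\pi}d\nu(s_V).
\]
The tuples $a_B$ and $s_B$ are listed in increasing order of the index.

\begin{theorem}[Large-scale eigenstate thermalization to all orders]\label{thm:eth}
Let $(X_n)$ satisfy \textbf{(BSC)}, \textbf{(EXP)}, and \textbf{(UND)}, with any choice of orthonormal eigenbases. Let $a_1,\dots,a_k$ be uniformly bounded observables on $X_n$, and let $f_1,\dots,f_k$ be fixed admissible functions. Then the following hold as $n\to\infty$.
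\begin{itemize}
\item[(i)] The sum over pairwise distinct indices satisfies
\[
\frac1{|X_n|}\sum_{\substack{j_1,\dots,j_k\\ \mathrm{distinct}}}\ \prod_{i=1}^kf_i(\rho_{j_i})\langle\psi_{j_i},a_i\psi_{j_{i+1}}\rangle
=\int\kappa(a_1,\dots,a_k;s_1,\dots,s_k)\prod_{i=1}^kf_i(s_i)\,d\nu(s_i)+o(1).
\]
\item[(ii)] For every non-crossing partition $\pi$, we have $S_\pi=\cK_\pi(f_1,\dots,f_k)+o(1)$.
\item[(iii)] For every crossing partition $\pi$, we have $S_\pi=o(1)$.
\end{itemize}
\end{theorem}

The parameters $\rho_j$ have asymptotic density $|X_n|\,d\nu$. Hence (i) says that the local average of the cyclic product is $|X_n|^{1-k}\kappa$, and (i)--(iii) are the predictions (I)--(III). The energies may reach the bottom $\frac14$ of the spectrum of $\HH$.

Theorem \ref{thm:known} is contained in the case $k=2$. The partition with one block gives quantum ergodicity. The partition with two blocks gives quantum mixing, because $\kappa$ is bounded. It also replaces the upper bound by an asymptotic formula of the kind proposed by Feingold and Peres \cite{FP86}.

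We turn to (IV). By \textbf{(BSC)} we can choose $R_n\to\infty$ with
\begin{equation}\label{eq:Rn}
\vartheta_{X_n}(R_n)\le e^{-R_n}.
\end{equation}
Fix $s_0>0$. Let $I_n=[s_0,s_0+\delta_n]$ and $N_n=\#\{j:\rho_j\in I_n\}$, and define the $N_n\times N_n$ matrices
\[
M_n(a)=\sqrt{\frac{|X_n|}{N_n}}\,\big(\langle\psi_j,a\psi_l\rangle\big)_{\rho_j,\rho_l\in I_n},\qquad
D_n=\diag\Big(\frac{\rho_j-s_0}{\delta_n}\Big)_{\rho_j\in I_n}.
\]

\begin{theorem}[Semicircle law]\label{thm:semi}
Assume \textbf{(BSC)}, \textbf{(EXP)}, and \textbf{(UND)}. Suppose that $\delta_n\to0$ and $\delta_nR_n\to\infty$. Then $N_n\sim|X_n|\nu(I_n)$. For uniformly bounded mean-zero observables $a_i$ and Riemann integrable functions $f_i$ on $[0,1]$, we have
\begin{equation}\label{eq:wick}
\frac1{N_n}\tr\prod_{i=1}^kf_i(D_n)M_n(a_i)
=\sum_{\substack{\pi\in\NC([k])\\ \pi^c\ \mathrm{a\ pairing}}}\ \prod_{\{i,i'\}\in\pi^c}\kappa(a_i,a_{i'};s_0,s_0)\prod_{V\in\pi}\int_0^1\prod_{i\in V}f_i(x)\,dx+o(1).
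\end{equation}
In particular, if $a$ has mean zero and $\kappa(a,a;s_0,s_0)\to v_0>0$, then the empirical eigenvalue distribution of $M_n(a)$ converges weakly to
\[
\frac1{2\pi v_0}\sqrt{(4v_0-x^2)_+}\,dx .
\]
\end{theorem}

The right-hand side of \eqref{eq:wick} is the moment formula for a semicircular family that is free from $D_n$; see \cite{NS06}. So the joint moments of the Hamiltonian and of any finite set of observables are asymptotically those obtained by replacing the observables with correlated Gaussian random matrices.

The theorems apply to the principal congruence covers of a compact arithmetic surface defined over $\mathbb Q$. For these, \textbf{(EXP)} follows from Selberg's bound \cite{Sel65} and the Jacquet--Langlands correspondence. By Katz, Schaps, and Vishne \cite{KSV07}, one can take $R_n\asymp\log g_n$, where $g_n$ is the genus. Thus the semicircle law holds on these explicit surfaces as soon as $\delta_n\to0$ and $\delta_n\log g_n\to\infty$.

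\begin{remark}[The variance]\label{rmk:var}
Expanding $a$ in eigenfunctions gives
\[
\kappa(a,a;s,s')=\sum_{l\ge1}\frac{|\langle\psi_l,a\rangle|^2}{|X|}\int_\HH\phi_{\rho_l}\phi_s\phi_{s'}\,dx ,
\]
where the spherical functions are centered at $o$. By Mizony's formula \cite{Miz76}, the integral is a positive constant times
\[
\prod_{\pm,\pm,\pm}\Gamma\Big(\frac14+\frac i2(\pm\rho_l\pm s\pm s')\Big)\Big/\prod_{t\in\{\rho_l,s,s'\}}\Gamma\Big(\frac12+it\Big)\Gamma\Big(\frac12-it\Big),
\]
which is positive. If the $X_n$ cover a fixed surface and the observables are pulled back from it, then $m$, and hence every $\kappa$, is independent of $n$. In that case the semicircle is non-degenerate for every nonzero mean-zero $a$ and every $s_0>0$.
\end{remark}

The result also has a dynamical form. Put $H=\sqrt{-\Delta-1/4}$ and $\tau=|X|^{-1}\tr$.

\begin{corollary}[Decay of out-of-time-order correlations]\label{cor:otoc}
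In the setting of Theorem \ref{thm:eth}, let $k\ge2$ and let the $a_i$ have mean zero. Let $f\in C_c^\infty(0,\infty)$, and put $b_i(t)=e^{itH}f(H)a_if(H)e^{-itH}$. Then for every $A>0$ and all real $t_1,\dots,t_k$, with $t_0=t_k$,
\[
\limsup_{n\to\infty}\big|\tau\big(b_1(t_1)\cdots b_k(t_k)\big)\big|\ll_A\big(1+\min_i|t_i-t_{i-1}|\big)^{-A}.
\]
\end{corollary}

This has no counterpart in the large-energy limit at fixed times. There Egorov's theorem makes the observables commute, and the correlation of $a(t)\,a\,a(t)\,a$ tends to a positive constant as $t\to\infty$.

We next state the version for random surfaces.

\begin{theorem}[Probabilistic version]\label{thm:prob}
Let $X_g$ be a Weil--Petersson random surface of genus $g$. Let $\delta_g\to0$ with $\delta_g\log g\to\infty$. Then the asymptotic formulas of Theorems \ref{thm:eth} and \ref{thm:semi} hold in probability as $g\to\infty$. The convergence is uniform over all eigenbases and all observables bounded by $1$, and these may depend on $X_g$.
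\end{theorem}

All of the above rests on the following statement about a single surface. Let $\PW$ be the space of functions $h(s)=\int\hat h(t)e^{ist}\,dt$ with $\hat h\in C_c^\infty(\RR)$. We say that $h$ has \emph{type} $T$ if $\hat h$ is supported in $[-T,T]$.

\begin{theorem}[Quantitative version]\label{thm:quant}
Suppose that $\lambda_1(X)\ge\lambda_*>0$, that $\Inj_X\ge\ell_*>0$, and that $|a_i|\le1$.
\begin{itemize}
\item[(a)] The integral \eqref{eq:kappa} converges absolutely. On $\RR^k$, the function $\kappa$ and each of its partial derivatives are bounded in terms of $k$, $\lambda_*$, and the order of the derivative.
\item[(b)] If $h_1,\dots,h_k\in\PW$ are even and of type $T\ge1$, then
\[
\Big|\tau\big(h_1(H)a_1\cdots h_k(H)a_k\big)-\sum_{\pi\in\NC([k])}\cK_\pi(h_1,\dots,h_k)\Big|
\ll_{k,\ell_*}e^{2kT}\,\vartheta_X(kT)\prod_{i=1}^k\int|h_i|\,d\nu .
\]
\end{itemize}
\end{theorem}

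The passage from $X$ to $\HH$ by kernels of finite range follows \cite{LS17}. The use of decay of correlations inside an expanded trace is in the spirit of \cite{Hip25}. Free cumulants and their combinatorics are due to Speicher, see \cite{NS06}, and their role in ETH was identified in \cite{PFK22}. Bounding cumulants by splitting a configuration into distant clusters is a classical device; see \cite{BG20} for group actions. The same cactus structure describes unitarily invariant random matrices in the theory of traffics \cite{CDM24}. What is new is the convergence in Theorem \ref{thm:quant}(a), and the passage from traces to exact coincidences of indices in an arbitrary eigenbasis.

\subsection{Further discussions}

Our theorems are averaged over the spectrum, as is Theorem \ref{thm:known}. They do not bound individual matrix elements, so they do not settle the averaging-free question raised in \cite{Hip25}. They also do not show that individual entries are Gaussian, and they do not exclude $o(N_n)$ eigenvalues of $M_n(a)$ outside the support of the semicircle.

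The width $1/\log g$ is the limit of any method that only sees balls which embed in the surface. It is natural to expect Theorem \ref{thm:semi} to persist in polynomially short windows. It would also be interesting to let $s_0$ grow. Since observables commute in the large-energy limit, we expect the semicircle to emerge only when $1/\delta$ exceeds the Ehrenfest time, which is of order $\log s_0$.

\section{Preliminaries}

We refer to \cite{Iwa02,Hel84} for harmonic analysis on $\HH$, and to \cite{NS06} for non-crossing partitions. Implied constants may depend on $k$ and on the uniform bounds in the hypotheses.

\subsection{Hyperbolic plane}

Let $K$ be the stabilizer of $o$ in $G$. We give $K$ mass one, and we normalize the Haar measure on $G$ so that it projects to the area on $\HH$. Let $\Phi$ be a $G$-invariant function of finitely many points of $\HH$. Fix one of the points at $o$ and integrate over the others. Since $G$ is unimodular, the result does not depend on which point is fixed. We denote it by $\int_{/G}\Phi$.

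The spherical function is
\[
\phi_s(r)=\frac1{2\pi}\int_0^{2\pi}(\cosh r-\sinh r\cos\theta)^{-1/2+is}\,d\theta .
\]
For real $s$ this gives
\begin{equation}\label{eq:phi}
|\partial_s^\alpha\phi_s(r)|\le r^\alpha\phi_0(r),\qquad \phi_0(r)\ll(1+r)e^{-r/2}.
\end{equation}
For even $h\in\PW$ put
\begin{equation}\label{eq:inv}
\check h(r)=\int h(s)\phi_s(r)\,d\nu(s).
\end{equation}
The map $h\mapsto\check h$ is a bijection onto the smooth compactly supported radial functions. If $h$ has type $T$, then $\check h(r)=0$ for $r>T$. The operator with kernel $\check h(d(x,y))$ multiplies each eigenfunction with parameter $s$ by $h(s)$. More generally, convolution with a compactly supported radial measure $\mu$ multiplies it by $\int\phi_s\,d\mu$.

We use the following approximation. Let $f$ be real, Riemann integrable, and supported in $[-S,S]$. Fix an even nonnegative $\chi\in\PW$ with $\chi\ge1$ on $[-S,S]$. For every $\epsilon\in(0,1)$ there are real $w^\pm\in\PW$, even if $f$ is even, such that
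\begin{equation}\label{eq:sand}
w^-\le f\le w^+,\qquad |w^\pm|\ll_f\chi,\qquad\int_\RR(w^+-w^-)(1+|x|)\,dx\le\epsilon .
\end{equation}
To see this, bracket $f/\chi$, extended by zero, between two continuous compactly supported functions. Convolve these with an approximate identity in $\PW$, add or subtract a small constant, and multiply by $\chi$.

\subsection{Hyperbolic surfaces}

For an operator $B$ on $L^2(X)$ put $\|B\|_p=\tau(|B|^p)^{1/p}$. These norms satisfy H\"older's inequality. For even $h\in\PW$, the operator $h(H)$ has kernel $\sum_{\gamma\in\Gamma}\check h(d(x,\gamma y))$.

Under \textbf{(UND)} we have $\#\{j:\lambda_j\le S\}\ll|X_n|(1+S)$. If \textbf{(BSC)} also holds, the large-scale Weyl law \cite[Sec.~9]{LS17} gives
\begin{equation}\label{eq:weyl}
\#\{j:\lambda_j\le\tfrac14\}=o(|X_n|),\qquad\frac1{|X_n|}\sum_{\rho_j\ge0}f(\rho_j)\to\int f\,d\nu .
\end{equation}
Here $f$ is admissible, or continuous and rapidly decaying.

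For $F\in L^2(\Gamma\backslash G)$ write $F^g(\Gamma h)=F(\Gamma hg)$. Let $g_t=\diag(e^{t/2},e^{-t/2})$, with $o=i$.

\begin{theorem}[Cowling--Haagerup--Howe \cite{CHH88}]\label{thm:chh}
If $\lambda_1(X)\ge\lambda_*>0$, then there are $C>0$ and $\beta\in(0,1]$, depending only on $\lambda_*$, with the following property. For all mean-zero $F,F'\in L^2(\Gamma\backslash G)$ that are eigenvectors of $K$, and all $t\ge0$,
\[
|\langle F,(F')^{g_t}\rangle|\le Ce^{-\beta t}\|F\|_2\|F'\|_2 .
\]
\end{theorem}

Indeed, each irreducible constituent of the mean-zero subspace is either tempered or a complementary series with eigenvalue at least $\lambda_*$. Its $K$-finite matrix coefficients therefore lie in $L^p(G)$ for some $p=p(\lambda_*)$. The corollary to \cite[Thm.~2]{CHH88} then bounds the coefficients of unit $K$-eigenvectors by a fixed positive power of $\phi_0$. It matters for us that $C$ does not depend on the $K$-types.

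\subsection{Non-crossing partitions}

A partition is \emph{crossing} if there are $p<p'<q<q'$ with $p,q$ in one block and $p',q'$ in another. Every non-crossing partition has a block that is an interval. The map $\pi\mapsto\pi^c$ is the Kreweras complement. It is a bijection of $\NC([k])$, and
\begin{equation}\label{eq:krew}
|\pi|+|\pi^c|=k+1 .
\end{equation}
We write $\pi'\ge\pi$ if $\pi'$ is coarser than $\pi$.

Gluing two vertices $p<q$ of the $k$-cycle produces two cycles: an inner one with edges $p,\dots,q-1$, and an outer one with the remaining edges. The non-crossing partitions that join $p$ and $q$ correspond bijectively to pairs of non-crossing partitions, one for each cycle. The cactus of such a partition consists of the two smaller cacti glued at a vertex. We call this the \emph{gluing property}.

\section{Proof ideas}

After unfolding, the trace $\tau(h_1(H)a_1\cdots h_k(H)a_k)$ is an integral over closed polygons $x_1,\dots,x_k$ in $\HH$. The integrand is $m(x_1,\dots,x_k)$ times one kernel for each side. We expand $m$ by \eqref{eq:cum}. A block that is an interval can be integrated out, and the result is an invariant operator, hence again a function of $H$. Repeating this step produces the cactus integrals. This is done in Section \ref{sec:spec}.

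The real question is whether \eqref{eq:kappa} converges. A large polygon in $\HH$ is close to a tree, and it traverses each edge of the tree an even number of times. An edge of length $\ell$ contributes volume $e^\ell$, and each traversal contributes $e^{-\ell/2}$. An edge traversed at least four times therefore gives exponential decay. An edge traversed twice is exactly critical. But such an edge splits the polygon into two arcs, and free cumulants vanish when two arcs are independent. Mixing makes the arcs nearly independent, and this gives the missing decay. This is carried out in Section \ref{sec:geom}.

Traces only detect whether two energies are close, whereas Theorem \ref{thm:eth} asks whether two indices are equal. In Section \ref{sec:coin} we deduce from the trace formula two facts about any word in the observables and functions of $H$. Its diagonal is close to a function of $H$, and its off-diagonal entries are small in $\ell^4$. The first fact removes non-crossing coincidences, and the second removes crossings.

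Finally, in a window of width $\delta$ the term $\cK_\pi$ has size $\delta^{|\pi|}$, because $\kappa$ is bounded. For mean-zero observables the largest terms come from non-crossing pairings. These give the moments of the semicircle law.

\section{Geometric data}\label{sec:geom}

In this section we prove that the integral defining $\kappa$ converges, with exponential room to spare.

\begin{proposition}[Geometric data]\label{prp:geom}
Suppose that $\lambda_1(X)\ge\lambda_*>0$ and $|a_i|\le1$. There is $\eta=\eta(k,\lambda_*)>0$ such that
\[
\int_{/G}|c(x_1,\dots,x_k)|\,e^{\eta\diam(x_1,\dots,x_k)}\prod_{i=1}^k\phi_0\big(d(x_{i-1},x_i)\big)\ll_{k,\lambda_*}1 .
\]
\end{proposition}

The proof uses three lemmas, which are stated and proved at the end of the section.

\begin{proof}[Proof of Proposition \ref{prp:geom}]
We may assume that $k\ge2$. Put $\eta=\beta/(8k)$, with $\beta$ as in Theorem \ref{thm:chh}.

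Consider a tree $\cT$ with at most $2k$ vertices, among them $1,\dots,k$, all of whose leaves lie in $[k]$. There are finitely many such trees. Removing an edge $e$ splits $[k]$ into two nonempty sets. Let $n_e$ be the number of $i$ modulo $k$ for which $i-1$ and $i$ are separated by $e$. This number is even and positive. If $n_e=2$, then one of the two sets is an interval. When the vertices $w$ are placed at points $x_w\in\HH$, let $\ell_e$ be the distance between the endpoints of $e$, and put $L=\sum_e\ell_e$.

Given $x_1,\dots,x_k$, Lemma \ref{lem:tree} provides such a tree, and positions for its other vertices, with
\[
\sum_{i=1}^kd(x_{i-1},x_i)\ge\sum_en_e\ell_e-O(1).
\]
Also $\diam(x_1,\dots,x_k)\le L$. By \eqref{eq:phi},
\[
e^{\eta\diam(x_1,\dots,x_k)}\prod_i\phi_0\big(d(x_{i-1},x_i)\big)\ll e^{2\eta L}\prod_ee^{-n_e\ell_e/2}.
\]
This remains true if each additional vertex is moved by at most $1$. We average over these moves and sum over the trees. It then suffices to bound, for each $\cT$,
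\begin{equation}\label{eq:treeint}
\int_{/G}|c(x_1,\dots,x_k)|\,e^{2\eta L}\prod_ee^{-n_e\ell_e/2},
\end{equation}
where the integral is over the positions of all the vertices of $\cT$.

Split \eqref{eq:treeint} into the regions $\ell_e\in[r_e,r_e+1)$, with integers $r_e\ge0$. Put $r=\sum_er_e$. Integrating one edge at a time shows that such a region has volume $O(e^r)$. Let $e_*$ be an edge for which $r_e$ is largest, so that $r_{e_*}\ge r/(2k)$. We claim that the region contributes
\begin{equation}\label{eq:region}
\ll\exp(2\eta r-\beta r_{e_*})\le\exp\big(-\beta r/(4k)\big).
\end{equation}
This bound is summable over $(r_e)$, so the claim proves the proposition.

If $n_{e_*}\ge4$, then \eqref{eq:region} follows from $|c|\ll1$ and $n_e\ge2$.

Suppose that $n_{e_*}=2$. Let $u$ and $v$ be the endpoints of $e_*$, and let $S$ be the set of $i\in[k]$ on the side of $u$. Fix $x_u=o$. For the vertices $w$ on the side of $v$, write $x_w=gy_w$ with $y_v=o$ and $g\in G$. The integral over these vertices becomes an integral over $g$ and over the $y_w$ with $w\ne v$. We have $\ell_{e_*}=d(o,go)$, and the other lengths do not depend on $g$.

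Freeze all the variables except $g$. For $B\subset[k]$ put
\[
F_B(\Gamma h)=\prod_{i\in B\cap S}a_i(hx_i),\qquad F_B'(\Gamma h)=\prod_{i\in B\setminus S}a_i(hy_i).
\]
These functions are bounded by $1$ and do not depend on $g$. They satisfy
\[
m(x_B)-m(x_{B\cap S})\,m(x_{B\setminus S})=\Cov\big(F_B,(F'_B)^g\big),
\]
where the covariance is taken on $\Gamma\backslash G$. By Lemma \ref{lem:vanish},
\[
|c(x_1,\dots,x_k)|\ll\sum_B\big|\Cov\big(F_B,(F'_B)^g\big)\big|.
\]
By Lemma \ref{lem:mix}, the integral of the right-hand side over $d(o,go)\in[r_{e_*},r_{e_*}+1)$ is $O(e^{(1-\beta)r_{e_*}})$. The frozen variables range over a set of volume $O(e^{r-r_{e_*}})$. The weight in \eqref{eq:treeint} is $O(e^{2\eta r-r})$. Multiplying these bounds gives \eqref{eq:region}.
\end{proof}

The first lemma is Gromov's tree approximation \cite{Gro87}.

\begin{lemma}\label{lem:tree}
Let $x_1,\dots,x_k\in\HH$. There is a tree with at most $2k$ vertices, including $1,\dots,k$ and with all leaves among these, that can be drawn in $\HH$ as follows. Vertex $i$ is placed at $x_i$. The edges are geodesic segments, possibly of length zero. The path in the tree from $i$ to $i'$ has length at most $d(x_i,x_{i'})+O_k(1)$.
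\end{lemma}

\begin{proof}
Start from $x_1$ and add the points one at a time. Join $x_i$ to a nearest point $p$ of the tree already drawn, and make $p$ a vertex if it is not one. We show by induction that every path in the tree exceeds the distance between its endpoints by a bounded amount.

Let $x$ lie on the new segment and let $y$ lie on the old tree. Then $p$ is also a nearest point of the old tree to $x$. By the induction hypothesis and the Morse lemma, the geodesic $[p,y]$ stays within a bounded distance of the old tree. Hence $d(x,[p,y])\ge d(x,p)-O(1)$. Since triangles are thin,
\[
d(x,[p,y])=\tfrac12\big(d(x,p)+d(x,y)-d(p,y)\big)+O(1).
\]
Therefore $d(x,y)\ge d(x,p)+d(p,y)-O(1)$, which completes the induction.
\end{proof}

The second lemma says that free cumulants vanish when two arcs are independent.

\begin{lemma}\label{lem:vanish}
Let $S$ be a nonempty proper subset of $[k]$ such that $S$ or its complement is an interval. Let $m(B)$, for $B\subset[k]$, be numbers bounded by $1$, with $m(\emptyset)=1$. Let $c(B)$ be their free cumulants. Then
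\[
|c([k])|\ll_k\sum_B|m(B)-m(B\cap S)\,m(B\setminus S)| .
\]
\end{lemma}

\begin{proof}
The cumulant is a fixed polynomial in the numbers $m(B)$. It therefore suffices to show that it vanishes when $m(B)=m(B\cap S)m(B\setminus S)$ for all $B$. By induction on $k$, we have $c(B)=0$ for every proper subset $B$ that meets both $S$ and its complement $S'$. Since one of $S$ and $S'$ is an interval, any non-crossing partition of $S$ and any non-crossing partition of $S'$ together form a non-crossing partition of $[k]$. So \eqref{eq:cum} reads $m([k])=c([k])+m(S)m(S')$, and $c([k])=0$.
\end{proof}

The functions $F_B$ above have no uniform regularity, so their correlations need not decay pointwise at a uniform rate. The third lemma shows that they do decay on average.

\begin{lemma}\label{lem:mix}
For all $F,F'\in L^2(\Gamma\backslash G)$ and $r\ge0$,
\[
\int_{r\le d(o,go)<r+1}\big|\Cov\big(F,(F')^g\big)\big|\,dg\ll_{\lambda_*}e^{(1-\beta)r}\|F\|_2\|F'\|_2 .
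\]
\end{lemma}

\begin{proof}
We may assume that $F$ and $F'$ have mean zero. Decompose them into $K$-eigenvectors, $F=\sum_pF_p$ and $F'=\sum_qF'_q$. Parseval's identity on $K\times K$ and Theorem \ref{thm:chh} give
\[
\int_K\int_K\big|\langle F,(F')^{\omega g_t\omega'}\rangle\big|^2\,d\omega\,d\omega'=\sum_{p,q}\big|\langle F_p,(F_q')^{g_t}\rangle\big|^2\le C^2e^{-2\beta t}\|F\|_2^2\|F'\|_2^2 .
\]
Now use $dg=2\pi\sinh t\,d\omega\,dt\,d\omega'$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Spectral data}\label{sec:spec}

We now compute traces of words in the observables and functions of $H$. By Proposition \ref{prp:geom} and \eqref{eq:phi}, the functions $\kappa$ are well defined and bounded, as are their derivatives.

\begin{proposition}[Spectral data]\label{prp:spec}
The estimate of Theorem \ref{thm:quant}(b) holds. Moreover, in the setting of Theorem \ref{thm:eth},
\begin{equation}\label{eq:trace}
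\tau\big(f_1(H)a_1\cdots f_k(H)a_k\big)=\sum_{\pi\in\NC([k])}\cK_\pi(f_1,\dots,f_k)+o(1).
\end{equation}
\end{proposition}

We first unfold the trace. The resulting integral over $\HH$ is evaluated exactly in Lemma \ref{lem:cactus}.

\begin{proof}[Proof of Proposition \ref{prp:spec}]
Let $\mathcal F$ be a fundamental domain of $X$. Unfolding all the variables except $x_k$ gives
\[
\tr\big(h_1(H)a_1\cdots h_k(H)a_k\big)=\sum_{\gamma\in\Gamma}\int_{\mathcal F}\int_{\HH^{k-1}}\prod_{i=1}^k\check h_i\big(d(x_{i-1},x_i)\big)a_i(x_i)\,dx_1\cdots dx_{k-1}\,dx_k ,
\]
where now $x_0=\gamma x_k$.

A term with $\gamma\ne1$ requires $d(x_k,\gamma x_k)\le kT$, and so $\Inj_X(x_k)<kT$. By a packing argument, each $x_k$ has $O_{\ell_*}(e^{kT})$ such elements $\gamma$. The inner integral is $O(e^{kT}\prod_i\|\check h_i\|_\infty)$, and $\|\check h_i\|_\infty\le\int|h_i|\,d\nu$. These terms are therefore within the stated error.

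In the term $\gamma=1$, the product of kernels is $G$-invariant. Averaging over the placements of the configuration shows that this term equals
\[
|X|\int_{/G}m(x_1,\dots,x_k)\prod_{i=1}^k\check h_i\big(d(x_{i-1},x_i)\big).
\]
By \eqref{eq:cum} and Lemma \ref{lem:cactus}, this is $|X|\sum_\pi\cK_\pi(h_1,\dots,h_k)$. Theorem \ref{thm:quant}(b) follows.

For fixed $h_i$, the error tends to zero by \textbf{(BSC)}. To prove \eqref{eq:trace}, we may take the $f_i$ real. Extend them evenly, and let $h_i$ be the majorant of $f_i$ given by \eqref{eq:sand}. By \eqref{eq:weyl},
\[
\limsup_n\|f_i(H)-h_i(H)\|_k^k\ll\epsilon,\qquad\limsup_n\|h_i(H)\|_k\ll1 .
\]
By H\"older's inequality, replacing each $f_i$ by $h_i$ changes the left-hand side of \eqref{eq:trace} by $O(\epsilon^{1/k})+o(1)$. Since $\kappa$ is bounded, it changes the right-hand side by $O(\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

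\begin{lemma}\label{lem:cactus}
For $\pi\in\NC([k])$ and even $h_1,\dots,h_k\in\PW$,
\[
\int_{/G}\ \prod_{B\in\pi^c}c(x_B)\prod_{i=1}^k\check h_i\big(d(x_{i-1},x_i)\big)=\cK_\pi(h_1,\dots,h_k).
\]
\end{lemma}

\begin{proof}
We use induction on $|\pi^c|$. If $\pi^c$ has one block, insert \eqref{eq:inv} for each kernel and exchange the integrals. Proposition \ref{prp:geom} justifies the exchange, and the result is $\cK_\pi$.

Otherwise, let $B=\{p,\dots,q\}$ be a block of $\pi^c$ that is an interval, and read indices modulo $k$. Fix $x_p=o$, and let $\mu$ be the image under $(x_{p+1},\dots,x_q)\mapsto x_q$ of the measure
\[
c(x_B)\prod_{i=p+1}^q\check h_i\big(d(x_{i-1},x_i)\big)\,dx_{p+1}\cdots dx_q .
\]
If $p=q$, this is a point mass at $o$ with weight $c(x_p)$. The measure $\mu$ is radial and compactly supported. By \eqref{eq:inv} and Proposition \ref{prp:geom}, for real $s$ its transform is
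\[
\Sigma(s)=\int\phi_s\,d\mu=\int\kappa(a_B;s,s_{p+1},\dots,s_q)\prod_{i=p+1}^qh_i(s_i)\,d\nu(s_i).
\]

In the integral of the lemma, fix a point outside $B$ and integrate out $x_p,\dots,x_q$. This produces the kernel, between $x_{p-1}$ and $x_{q+1}$, of the composition of the convolutions with $\check h_p$, $\mu$, and $\check h_{q+1}$. That kernel is smooth, radial, and compactly supported. It therefore equals $\check h$ for the even function $h=h_p\Sigma h_{q+1}\in\PW$. We are left with an integral of the same form, with the block $B$ removed and with $h$ in place of the pair $h_p,h_{q+1}$.

In the cactus of $\pi$, the loop $B$ is attached to the rest at the glued vertex $p\sim q+1$. Its other vertices $p+1,\dots,q$ are singletons. Integrating out $s_{p+1},\dots,s_q$ in $\cK_\pi$ removes this loop and places the same function $h$ at the glued vertex. The induction hypothesis finishes the proof.
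\end{proof}

\section{Coinciding indices}\label{sec:coin}

Throughout this section we work in the setting of Theorem \ref{thm:eth}. Define
\[
Z_\pi=\sum_{\pi'\ge\pi}S_{\pi'} .
\]
This is the sum in which the indices in each block of $\pi$ are required to be equal, with no other restriction.

\begin{proposition}[Coinciding indices]\label{prp:coin}
For every partition $\pi$ of $[k]$,
\begin{equation}\label{eq:coin}
Z_\pi=\sum_{\substack{\pi'\in\NC([k])\\ \pi'\ge\pi}}\cK_{\pi'}(f_1,\dots,f_k)+o(1).
\end{equation}
\end{proposition}

It suffices to prove this along a subsequence of any given subsequence. Add the constant function $1$ to the list of observables. By the Arzel\`a--Ascoli theorem, we may assume that for every finite tuple from the list, $\kappa$ converges locally uniformly to a bounded continuous function. For the rest of the section, $\kappa$ and $\cK_\pi$ refer to these limits. We write $f$ for the operator $f(H)$, and $B_{jl}$ for the matrix elements of an operator $B$.

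A \emph{word} is a sequence of operators
\[
W=f_1b_1f_2\cdots f_rb_rf_{r+1},\qquad r\ge1,
\]
where the $b_i$ belong to the list and the $f_i$ are fixed admissible functions. Its \emph{symbol} $W^\sharp(s)$ is obtained from
\[
\sum_{\pi\in\NC([r])}\cK_\pi(f_1f_{r+1},f_2,\dots,f_r),
\]
formed with the observables $b_i$, by setting $s_1=s$ and omitting the integration over this variable. The symbol is admissible. We extend it by linearity to combinations of words. An admissible $f$ is itself a word, namely $f\cdot1\cdot\mathbf 1_{[0,S]}$ for large $S$, and its symbol is $f$. By \eqref{eq:trace},
\begin{equation}\label{eq:symbol}
\tau(fW)\to\int fW^\sharp\,d\nu\qquad\text{for every admissible }f .
\end{equation}
Lemma \ref{lem:words} below shows that the diagonal of $W$ is close to $W^\sharp$, and that its other entries are small.

\begin{proof}[Proof of Proposition \ref{prp:coin}]
We use induction on $k+|\pi|$, for all choices of observables from the list and of admissible functions. If all the blocks of $\pi$ are singletons, then \eqref{eq:coin} is \eqref{eq:trace}.

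We shall impose equalities of indices by random phases. Let $(\zeta_j)$ be independent and uniform on the unit circle. Then $\mathbb E\,\zeta_j\overline{\zeta_l}=\mathbf 1_{j=l}$. So any set of equalities can be imposed by inserting random diagonal unitary operators at the vertices concerned and taking the expectation. This does not increase operator norms. No phase is inserted at a singleton.

Suppose that $\pi$ has a block with more than one element. Choose $p<q$ in a common block $V$, with $q-p$ as small as possible.

\emph{Case 1: every vertex strictly between $p$ and $q$ is a singleton.} Put $W=f_pa_p\cdots a_{q-1}f_q$. We sum over the indices between $p$ and $q$, keep the equality $j_p=j_q$, and impose the other equalities by phases. This gives
\[
Z_\pi=\mathbb E\,\tau\big(\diag(W)\,Y\big),
\]
where $\diag(W)$ is the diagonal part of $W$ and $Y$ has bounded operator norm. The operator $\diag(W)-W^\sharp$ has rank $O(|X_n|)$. By Lemma \ref{lem:words}(a), its $\|\cdot\|_2$-norm tends to zero, and hence so does its $\|\cdot\|_1$-norm. Up to $o(1)$, therefore, $Z_\pi$ equals the corresponding sum for the outer cycle, with the function $W^\sharp$ at the glued vertex.

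By the gluing property, the sum on the right-hand side of \eqref{eq:coin} undergoes exactly the same reduction. Indeed, $\pi$ puts no condition on the partition of the inner cycle, and the sum over these partitions produces $W^\sharp$. The induction hypothesis applies to the outer cycle.

\emph{Case 2: some vertex strictly between $p$ and $q$ is not a singleton.} Let $p'$ be the first such vertex and let $V'$ be its block. By the minimality of $q-p$, we have $V'\ne V$, and $V'$ contains a vertex $q'$ outside $[p,q]$. The vertices $p,p',q,q'$ occur in this cyclic order, so $V$ and $V'$ cross. Let $\tilde\pi$ be obtained from $\pi$ by merging $V$ and $V'$. Every non-crossing $\pi'\ge\pi$ satisfies $\pi'\ge\tilde\pi$. Hence the right-hand side of \eqref{eq:coin} is the same for $\pi$ and $\tilde\pi$, and it remains to show that $Z_\pi-Z_{\tilde\pi}\to0$.

This difference is the part of $Z_\pi$ in which $j_p\ne j_{p'}$. Keep the equalities $j_p=j_q=j$ and $j_{p'}=j_{q'}=l$, and impose the others by phases. Then
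\[
|Z_\pi-Z_{\tilde\pi}|\le\frac1{|X_n|}\,\mathbb E\sum_{j\ne l}|W_{jl}|\,|Y_{lj}|\,|Y'_{jl}|\,|Y''_{lj}| .
\]
Here $W=f_pa_p\cdots a_{p'-1}f_{p'}$ is a word without phases, and $Y,Y',Y''$ have bounded operator norms. The indices $j$ and $l$ range over a set of size $O(|X_n|)$. Over this set, the fourth powers of the entries of each of $Y,Y',Y''$ have sum $O(|X_n|)$. By H\"older's inequality,
\[
|Z_\pi-Z_{\tilde\pi}|\ll\Big(\frac1{|X_n|}\sum_{j\ne l}|W_{jl}|^4\Big)^{1/4}.
\]
This tends to zero by Lemma \ref{lem:words}(b).
\end{proof}

\begin{lemma}\label{lem:words}
Let $W$ be a linear combination of words, and put $U=W-W^\sharp$. Then
\[
\mathrm{(a)}\quad\frac1{|X_n|}\sum_j|U_{jj}|^2\to0,\qquad\qquad\mathrm{(b)}\quad\frac1{|X_n|}\sum_{j,l}|U_{jl}|^4\to0 .
\]
\end{lemma}

\begin{proof}
The operator $U$ is a combination of words, and $U^\sharp=0$. Since the observables are real, $U^*$ is also a combination of words. Let $[0,S]$ contain the supports of all the functions involved. For an interval $I\subset[0,S]$ put $P_I=\mathbf 1_I(H)$.

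Apply \eqref{eq:trace} to $\tau(P_{I'}UP_IU^*)$. By the gluing property, the partitions that join the two vertices carrying $P_I$ and $P_{I'}$ contribute
\[
\int_{I\cap I'}U^\sharp(U^*)^\sharp\,d\nu=0 .
\]
In every other term, two different variables are confined to $I$ and $I'$, and the integrand is bounded. Hence
\begin{equation}\label{eq:twowin}
\lim_n\tau(P_{I'}UP_IU^*)\ll\nu(I)\nu(I'),
\end{equation}
with a constant independent of $I$ and $I'$.

Partition $[0,S]$ into finitely many intervals $I$ with $\nu(I)\le\epsilon$. Then
\[
\limsup_n\frac1{|X_n|}\sum_j|U_{jj}|^2\le\lim_n\sum_I\tau(P_IUP_IU^*)\ll\sum_I\nu(I)^2\ll\epsilon .
\]
This proves (a).

For (b), put $Q_I=UP_IU^*$, which is a combination of words. By \eqref{eq:symbol} and \eqref{eq:twowin}, we have $\big|\int_{I'}Q_I^\sharp\,d\nu\big|\ll\nu(I)\nu(I')$ for every interval $I'$. Hence $|Q_I^\sharp|\ll\nu(I)$ almost everywhere. Part (a), applied to $Q_I$, and \eqref{eq:weyl} now give
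\[
\frac1{|X_n|}\sum_j(Q_I)_{jj}^2\to\int|Q_I^\sharp|^2\,d\nu\ll\nu(I)^2 .
\]
Finally,
\[
\sum_l|U_{jl}|^4\le\sum_I\Big(\sum_{\rho_l\in I}|U_{jl}|^2\Big)^2=\sum_I(Q_I)_{jj}^2 .
\]
So the upper limit of the expression in (b) is $O(\epsilon)$.
\end{proof}

\section{Proof of main theorems}

We begin with the quantitative theorem, since the others depend on it.

\begin{proof}[Proof of Theorem \ref{thm:quant}]
By \eqref{eq:phi}, any derivative of the integrand of \eqref{eq:kappa} is bounded by a constant times the integrand in Proposition \ref{prp:geom}. This proves (a). Part (b) is contained in Proposition \ref{prp:spec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eth}]
Put $\cK_\pi=0$ when $\pi$ is crossing. Proposition \ref{prp:coin} says that
\[
\sum_{\pi'\ge\pi}(S_{\pi'}-\cK_{\pi'})\to0
\]
for every partition $\pi$. M\"obius inversion on the lattice of all partitions gives $S_\pi-\cK_\pi\to0$ for every $\pi$. This proves (ii) and (iii). Part (i) is the case of the partition into singletons.
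\end{proof}

For the next two proofs, note what happens when the observables have mean zero. Then $\cK_\pi=0$ if $\pi^c$ has a singleton. By \eqref{eq:krew}, every other $\pi$ satisfies
\begin{equation}\label{eq:count}
|\pi|\ge1+k/2,\qquad\text{with equality if and only if $\pi^c$ is a pairing.}
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:otoc}]
Apply \eqref{eq:trace} with $f_i(s)=f(s)^2e^{i(t_i-t_{i-1})s}$. By \eqref{eq:count}, each contributing $\pi$ has more than $k/2$ blocks, so it has a singleton $\{i\}$. Integrate by parts repeatedly in $s_i$, using Theorem \ref{thm:quant}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
Write $\delta=\delta_n$ and $v=\nu(I_n)\asymp\delta$. For a function $w$ on $\RR$, let $w^\flat$ be the operator that multiplies $\psi_j$ by $w((\rho_j-s_0)/\delta)$ if $\rho_j$ is real, and by zero otherwise. Let $\mathcal W_n(w_1,\dots,w_k)$ be the sum on the right-hand side of \eqref{eq:wick}, with the $f_i$ replaced by the $w_i$ and the integrals taken over $\RR$.

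\emph{Step 1: smooth windows.} Let $w\in\PW$ have type $L\ge1$, and put
\[
h(\rho)=w\Big(\frac{\rho-s_0}\delta\Big)+w\Big(\frac{-\rho-s_0}\delta\Big).
\]
This function is even and has type $L/\delta$. For any $T=O(1/\delta)$ we have $T=o(R_n)$. So \eqref{eq:Rn} shows that $e^{2kT}\vartheta_{X_n}(kT)=O(\delta^A)$ for every $A$.

We claim that
\begin{equation}\label{eq:flat}
\|h(H)-w^\flat\|_p=O(\delta^A)\qquad\text{for all }p\ge1\text{ and }A>0 .
\end{equation}
At real $\rho_j$ the difference is $O(\delta^A(1+\rho_j)^{-A})$, which is acceptable. At $\rho_j=i\theta$ it is $O(\delta^Ae^{L\theta/\delta})$. To sum these terms, take $u_0\in\PW$ such that $\hat u_0$ is even and nonnegative with integral one. Put $u(\rho)=u_0(\rho)\cos(pL\rho/\delta)$. Then $u^2\ge0$ on the spectrum, and $u(i\theta)^2\ge\frac14e^{pL\theta/\delta}$. Theorem \ref{thm:quant}(b), with $k=1$ and $a_1=1$, gives $\tau(u(H)^2)=O(1)$. This proves \eqref{eq:flat}.

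Now let $w_1,\dots,w_k\in\PW$, with associated functions $h_i$. By \eqref{eq:flat}, H\"older's inequality, and Theorem \ref{thm:quant}(b),
\[
\tau(w_1^\flat a_1\cdots w_k^\flat a_k)=\sum_\pi\cK_\pi(h_1,\dots,h_k)+O(\delta^A).
\]
The functions $\kappa$ are uniformly bounded and uniformly Lipschitz. Rescaling each variable therefore gives
\[
\cK_\pi(h_1,\dots,h_k)=v^{|\pi|}\Big(\prod_{B\in\pi^c}\kappa(a_B;s_0,\dots,s_0)\prod_{V\in\pi}\int_\RR\prod_{i\in V}w_i+o(1)\Big).
\]
Taking $k=1$ and $a_1=1$ yields
\begin{equation}\label{eq:shortweyl}
v^{-1}\tau(w^\flat)\to\int_\RR w .
\end{equation}
With \eqref{eq:sand}, this proves that $N_n\sim|X_n|v$. For mean-zero observables, \eqref{eq:count} yields
\begin{equation}\label{eq:smooth}
v^{-1-k/2}\,\tau(w_1^\flat a_1\cdots w_k^\flat a_k)=\mathcal W_n(w_1,\dots,w_k)+o(1).
\end{equation}

\emph{Step 2: sharp windows.} Put $\|B\|_{p,v}=(v^{-1}\tau(|B|^p))^{1/p}$, and
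\[
B_i(w,w')=v^{-1/2}w^\flat a_iw'^\flat .
\]
The norm $\|B_i(w,w')\|_{p,v}$ is monotone in $|w|$ and $|w'|$. Let $w,w'\in\PW$ be real and bounded by a constant times the function $\chi$ of \eqref{eq:sand}. For even $p$, the quantity $\|B_i(w,w')\|_{p,v}^p$ is the left-hand side of \eqref{eq:smooth} with $k=p$ and with the functions $w^2$ and $w'^2$ alternating. Each term of $\mathcal W_n$ contains an integral in which $w^2$ appears, and an integral in which $w'^2$ appears. Hence
\begin{equation}\label{eq:schatten}
\limsup_n\|B_i(w,w')\|_{p,v}^p\ll\min\big(\|w\|_{L^1},\|w'\|_{L^1}\big).
\end{equation}
By interpolation, this holds for every $p\ge2$.

We may take the $f_i$ real. Extend them by zero, and put $f_0=\mathbf 1_{[0,1]}$. The left-hand side of \eqref{eq:wick} is $1+o(1)$ times
\begin{equation}\label{eq:product}
v^{-1}\tau\big(f_0^\flat B_1(f_1,f_0)\cdots B_k(f_k,f_0)\big).
\end{equation}
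Choose $w_i^\pm$ for $f_i$ as in \eqref{eq:sand}, for $0\le i\le k$. Then $|f_i-w_i^+|\le w_i^+-w_i^-$. Take $p=k+1$. By monotonicity, \eqref{eq:shortweyl}, and \eqref{eq:schatten}, all $k+1$ factors in \eqref{eq:product} are bounded in $\|\cdot\|_{p,v}$. For the same reason, replacing every $f_i$ by $w_i^+$ changes each factor by $O(\epsilon^{1/p})+o(1)$ in this norm. By H\"older's inequality, it changes \eqref{eq:product} by $O(\epsilon^{1/p})+o(1)$.

After this replacement \eqref{eq:smooth} applies, and its main term differs from $\mathcal W_n(f_1,\dots,f_k)$ by $O(\epsilon)$. Letting $\epsilon\to0$ proves \eqref{eq:wick}.

Finally, take every $f_i$ equal to $1$ and every $a_i$ equal to $a$. The odd moments of $M_n(a)$ tend to zero. The moment of order $2r$ tends to $v_0^r$ times the number of non-crossing pairings of $[2r]$, which is the $r$th Catalan number. These are the moments of the semicircle law. That law has compact support, so convergence of moments implies weak convergence.
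\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prob}]
By Mirzakhani \cite{Mir13}, there is $\lambda_*>0$ such that $\lambda_1(X_g)\ge\lambda_*$ with probability tending to one. By the same paper, $\limsup_g\mathbb P(\Inj_{X_g}<\ell)\to0$ as $\ell\to0$. By Monk \cite{Mon22}, we have $\vartheta_{X_g}(\frac16\log g)\le g^{-1/6}$ with probability tending to one.

Let $\mathcal G_g(\ell)$ be the set of surfaces of genus $g$ that satisfy the first and third of these bounds and have $\Inj\ge\ell$. For fixed $\ell$, any sequence of surfaces taken from these sets satisfies \textbf{(BSC)}, \textbf{(EXP)}, and \textbf{(UND)}. It also satisfies \eqref{eq:Rn} with $R_g=\frac16\log g$. Apply Theorems \ref{thm:eth} and \ref{thm:semi} to a sequence of nearly worst choices of surface, eigenbasis, and observables. This shows that the errors tend to zero uniformly on $\mathcal G_g(\ell)$. Since $\liminf_g\mathbb P(\mathcal G_g(\ell))\to1$ as $\ell\to0$, the theorem follows.
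\end{proof}

\end{document}
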